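\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\scS}{\mathscr S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fe}{\mathfrak e}
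\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title[Free energies of many-body tilts]{Radius decay and Gevrey classes:\\ the free energies of long-range many-body tilts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Gibbs measures on $\Z^d$, $d\geq2$, tilted by $\beta\sum_{x,r}g_{x,r}$, where $g_{x,r}$ depends arbitrarily on the spins in a ball of radius $r$ and is exponentially small in $r$. Laslier and Lubetzky predicted that the free energy of such a system need not be analytic in $\beta$, even when the base measure is i.i.d. We confirm this and determine what replaces analyticity. A nonlinear function on $[-1,1]$ that vanishes at $0$ is the free energy of a strongly mixing system of this kind if and only if it has a positive second derivative and is Gevrey of order $(d+1)/2$. For decay $\exp(-cr^a)$ with $0<a<d$, the order is $(d+a)/(2a)$. Consequently, with no phase transition present, the free energy can be singular on any prescribed compact set, and its perturbation series can converge to the wrong function. We also show, with no mixing hypothesis, that the free energy of a generic tilt is analytic at no real $\beta$.
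\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix $d\geq2$ and a finite set of spins $\scS$. Let $B(x,r)$ be the $\ell_\infty$-ball of radius $r$ about $x\in\Z^d$, and let $B_r=B(0,r)$. An \emph{interaction} is a sequence $\fg=(g_r)_{r\geq0}$ of functions $g_r:\scS^{B_r}\to\R$, and $g_{x,r}$ is the translate of $g_r$ to $B(x,r)$. Its Hamiltonian and pressure are
\[
\cH^\fg_\Lambda:=\sum_{(x,r)\,:\,B(x,r)\subset\Lambda}g_{x,r}\,,\qquad
P(\fg):=\lim_{N\to\infty}\frac1{|B_N|}\log\sum_{\sigma\in\scS^{B_N}}e^{\cH^\fg_{B_N}(\sigma)}\,.
\]
We fix an exponent $0<a<d$, and assume throughout that every interaction satisfies
\begin{equation}\label{eq:decay}
\|\fg\|_c:=\sup_{r\geq0}\,e^{cr^a}\|g_r\|_\infty<\infty\qquad\mbox{for some $c>0$}\,.
\end{equation}
The main case is $a=1$, exponential decay in the radius. In the language of dynamical systems, these are the H\"older potentials on the full shift over $\Z^d$. Given a \emph{base} interaction $\fu$ and a \emph{tilt} $\fg$, the \emph{free energy} is
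\begin{equation}\label{eq:F}
F(\beta):=P(\fu+\beta\fg)-P(\fu)=\lim_{N\to\infty}\frac1{|B_N|}\log\E\big[e^{\beta\cH^\fg_{B_N}}\big]\,,
\end{equation}
where $\E$ refers to the base measure, proportional to $\exp(\cH^\fu_{B_N})$. We ask what $F$ can be when there is no phase transition.

For classical interactions the answer is that $F$ is analytic. This holds in one dimension under exponential decay \cite{Ruelle}, at high temperature when the interaction decays exponentially in the \emph{number} of spins involved \cite{Israel}, and for finite-range interactions under the strong mixing conditions of Dobrushin and Shlosman \cite{DS}, which are known for this reason as complete analyticity. Dobrushin and Martirosyan \cite{DM1} extended the last result to small perturbations that decay exponentially in the volume.

Decay in the radius is different. Dobrushin and Martirosyan \cite{DM2} (see also \cite{EF}) found that under any sub-volume decay there are arbitrarily small \emph{complex} interactions whose partition functions vanish in large cubes. This excludes analyticity uniformly in the volume, but does not by itself decide whether the limit $F$ is analytic for a real interaction; see \cite[\S2.3]{BK} and \cite[p.~958]{EFS}. On the real axis much of the classical theory survives. Bricmont and Kupiainen \cite{BK}, who were led to this class by coupled map lattices, proved uniqueness, exponential decay of correlations and $F\in C^\infty$ for small perturbations of completely analytic interactions. In the plane there are even convergent expansions, due to Jiang and Mazel \cite{JM} and, for an arbitrary nearest-neighbor base measure, to Laslier and Lubetzky \cite{LL}. The latter authors nevertheless predicted, from a heuristic computation of cumulants, that $F$ is not analytic in general \cite[Remarks~1.1 and~3.8]{LL}.

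Our main theorem identifies all the functions $F$ that occur. For a finite $V\subset\Z^d$ and a configuration $\tau$, let $\mu_{V}^{\tau,\fg}$ be the probability measure on configurations equal to $\tau$ off $V$ that is proportional to $\exp(\sum_{B(y,r)\cap V\neq\emptyset}g_{y,r})$. Set
\[
\fm_\fg(r):=\sup\big\|\mu_V^{\tau,\fg}(\sigma_x=\cdot)-\mu_V^{\tau',\fg}(\sigma_x=\cdot)\big\|_1\,,
\]
with the supremum over finite $V$, sites $x\in V$, and $\tau,\tau'$ that agree on $B(x,r)\setminus V$. We call $\fg$ \emph{strongly mixing} if $r^d\,\fm_\fg(r)\to0$. A function on a compact interval is \emph{Gevrey of order $s$} if it extends to a smooth function $f$ on a neighborhood of the interval with $|f^{(k)}|\leq A^{k+1}(k!)^s$ for some $A$ and all $k\geq0$. Order $1$ is analyticity. From now on,
\begin{equation}\label{eq:s}
s:=\frac{d+a}{2a}>1\,,\qquad\mbox{so that}\quad s=\frac{d+1}2\quad\mbox{when $a=1$}\,.
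\end{equation}

\begin{maintheorem}\label{thm:main}
The following are equivalent for a function $f:[-1,1]\to\R$.
\begin{enumerate}[(i)]
\item\label{it:system} There are a finite set $\scS$ and interactions $\fu,\fg$ satisfying \eqref{eq:decay} such that, for every $\beta\in[-1,1]$, the interaction $\fu+\beta\fg$ is strongly mixing and $F(\beta)=f(\beta)$.
\item\label{it:function} The function $f$ is Gevrey of order $s$ and vanishes at $0$, and either $f$ is linear or $f''>0$ on $[-1,1]$.
\end{enumerate}
Moreover, when \ref{it:function} holds one can take $\fu$ to be a nearest-neighbor interaction, and have
\begin{equation}\label{eq:uniform-mixing}
\fm_{\fu+\beta\fg}(r)\leq C\exp\big(-c\,r^{\min(a,1)}\big)\qquad\mbox{for all $r\geq0$ and $\beta\in[-1,1]$}\,.
\end{equation}
\end{maintheorem}

Thus strong mixing always gives derivative bounds of order $(k!)^s$, and it imposes no constraint on the free energy beyond these bounds and convexity. For $d=2$ and $a=1$ the growth is $(k!)^{3/2}$, which matches the heuristic in \cite{LL}. Our second result shows that the loss of analyticity is typical, whatever the base measure and the temperature.

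\begin{maintheorem}\label{thm:generic}
Let $|\scS|\geq2$, let $\fu$ be any interaction satisfying \eqref{eq:decay}, and let $c>0$. In the Banach space $\{\fg:\|\fg\|_c<\infty\}$, the tilts for which $F$ is analytic at no point of $\R$ form a residual set. If $\scS=\{\pm1\}$, the same holds in the subspace of spin-flip symmetric tilts.
\end{maintheorem}

The exponent in \eqref{eq:s} arises as follows. When $\beta$ acquires an imaginary part $t$, the law of a single spin becomes a complex measure of total mass $1$, and its total variation is $1+O(t^2)$, with no term linear in $t$. A term of radius $r$ should therefore contribute $\exp(-cr^a+Ct^2r^d)$, which is small as long as $t$ is below a constant times $r^{-(d-a)/2}$. Sums of functions of size $e^{-cr^a}$ that are holomorphic in strips of this width are exactly the Gevrey functions of order $s$.

To prove the upper bound away from product measures, we carry this quadratic estimate through a recursion for conditional marginals. The recursion is the one behind the sampler of Anand and Jerrum \cite{AJ}, combined with a decomposition by range in the manner of Kalikow \cite{Kalikow}. Extending a sampling procedure to complex weights is an idea used, for bounded range, by Liu, Wang, Yin and Yu \cite{LWYY}.

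For the converse, a term of radius $r$ reads $r^d$ coins whose bias depends on $\beta$, and so contributes a nearly arbitrary holomorphic function of $\beta$. This step is akin to simulating one coin from another, as in Nacu and Peres \cite{NP}. The difficulty is that each term alters the law of the coins it reads. We use a second layer of spins to assign disjoint sets of coins to the terms, and we cancel the remaining interaction between scales by an iteration on shrinking complex domains, in the spirit of \cite{Zehnder}. The iteration relies on the estimates from the upper bound.

\begin{remark}[Other realization results]
Kucherenko and Quas \cite{KQ} showed that every convex function satisfying the obvious constraints is, on a half-line, the pressure function of a merely continuous potential on a one-dimensional shift. Their equilibrium states move among disjoint subshifts as the temperature varies. They asked what happens for H\"older potentials. In one dimension the pressure is then analytic, and Ma and Pollicott \cite{MP} found further obstructions. Theorem~\ref{thm:main} answers the analogous question on $\Z^d$, $d\geq2$, on a compact interval in the strongly mixing regime and with the normalization \eqref{eq:F}.
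\end{remark}

\begin{remark}[Scope]
In Theorem~\ref{thm:main}, the set $\scS$ and the constant $c$ in \eqref{eq:decay} depend on $f$, whereas in Theorem~\ref{thm:generic} they are prescribed. We do not prove the Gevrey bound in the presence of phase coexistence, and we do not analyze the particular tilt proposed in \cite[Remark~3.8]{LL}.
\end{remark}

\subsection*{Applications}

\begin{example}[Tilted Ising models]
Let $a=1$, and consider tilts of the uniform measure on $\{\pm1\}^{\Z^d}$ with $\|g_r\|_\infty\leq e^{-C_\star(r+1)}$ for a large $C_\star$. These are strongly mixing (Fact~\ref{fact:dobrushin}), so $F$ is Gevrey of order $(d+1)/2$ on $[-1,1]$. By Theorem~\ref{thm:generic}, $F$ is nowhere analytic for a generic such tilt, however large $C_\star$ is. The same theorem applies to symmetric tilts of the low temperature Ising model. This confirms the prediction of \cite{LL} in both of the settings where that paper obtains a convergent cluster expansion.
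\end{example}

\begin{example}[A series converging to the wrong function]\label{ex:flat}
The function $\chi(\beta)=\exp(-|\beta|^{-1/(s-1)})$ is Gevrey of order $s$ and of no smaller order. For small $\epsilon>0$, Theorem~\ref{thm:main} gives a system satisfying \eqref{eq:uniform-mixing} whose free energy is $\beta^2+\epsilon\chi(\beta)$. Its perturbation series in $\beta$ consists of the single term $\beta^2$, and it equals the free energy at no $\beta\neq0$ in $[-1,1]$.
\end{example}

\begin{example}[Griffiths singularities on a prescribed set]
Singularities in the absence of long-range order are familiar from disordered systems \cite{Griffiths}. Here they occur without disorder, on any nonempty compact $K\subset(-1,1)$. Take distinct points $\beta_n$ dense in $K$, and let
\[
f(\beta)=\beta^2+\sum_n2^{-n}\epsilon_n\big(\chi(\beta-\beta_n)-\chi(\beta_n)\big)\,.
\]
This function is analytic off $K$. The sequences $(\epsilon_m)\in\ell^\infty$ for which it is analytic at a given $\beta_n$ form a proper $F_\sigma$ subspace, hence a meager set. For a generic small sequence, $f$ is therefore the free energy of a system satisfying \eqref{eq:uniform-mixing}, and its singular set in $(-1,1)$ is exactly $K$.
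\end{example}

\section{Proof of Theorem~\ref{thm:main}: regularity}\label{sec:regularity}

\subsection{Setup}
We write $\fg^{\leq R}$ for the interaction obtained by setting $g_r=0$ for $r>R$. We use three classical facts. For the first two see \cite[Chs.~8, 15 and 16]{Georgii}; the second is a standard consequence of Dobrushin's comparison theorem. The third is the two-constants theorem \cite[\S4.3]{Ransford}.

\begin{fact}\label{fact:pressure}
The pressure is convex, and $|P(\fg)-P(\fg')|\leq\sum_r\|g_r-g'_r\|_\infty$. Every interaction $\fg$ has a translation-invariant Gibbs measure, and for any such measure $\mu$ the functional $\fh\mapsto\mu(\sum_rh_r)$ is a subgradient of $P$ at $\fg$.
\end{fact}

\begin{fact}\label{fact:dobrushin}
Let $a'=\min(a,1)$ and $c>0$. If $\sum_{r\geq1}|B_r|^2e^{c(2r)^{a'}}\|g_r\|_\infty$ is below a suitable absolute constant, then $\fm_\fg(r)\leq Ce^{-cr^{a'}}$ for an absolute constant $C$. There is no condition on $g_0$.
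\end{fact}

\begin{fact}\label{fact:two}
Let $G$ be holomorphic on a bounded domain $\Omega\subset\C$, with $|G|\leq M_1$ on $\Omega$ and $|G|\leq M_0\leq M_1$ on a nondegenerate segment $J\subset\Omega$. Then $|G(z)|\leq M_0^{\omega}M_1^{1-\omega}$ for $z\in\Omega$, where $\omega=\omega(\Omega,J,z)>0$. If $\Omega$ is the unit disk, $J=(-1,1)$ and $z=iy$ with $|y|<\frac12$, one can take $\omega=1-2|y|$.
\end{fact}

Call $\fg$ \emph{trivial} if $\sum_{B(y,r)\ni0}g_{y,r}(\sigma)$ does not depend on $\sigma_0$. The next lemma is a version of the classical strict convexity of the pressure, and is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:convex}
If $\fg$ is trivial, then $F$ is linear. Otherwise, on every bounded interval, $F(\beta)-c\beta^2$ is convex for some $c>0$.
\end{lemma}

We also need an elementary estimate. For a complex function $H$ on a finite set with $|\Im H|\leq1$, put $\gamma_H:=e^H/\sum e^H$. Then
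\begin{equation}\label{eq:lip}
\|\gamma_H\|_1\leq2\,,\qquad\|\gamma_H-\gamma_{H'}\|_1\leq6\|H-H'\|_\infty\,.
\end{equation}
The first bound holds since $|\sum e^H|\geq\cos(1)\sum|e^H|$. The second holds since the derivative of $\gamma_H$ in a direction $D$ is $\gamma_H\cdot(D-\sum\gamma_HD)$.

\subsection{Holomorphic continuation}
Both halves of Theorem~\ref{thm:main} rest on the following proposition.

\begin{proposition}\label{prop:tube}
Let $\fu$ be strongly mixing, with $\|\fu\|_c<\infty$. Put $c':=4^{-a-1}c$ and $\kappa_R:=9^{-d}c'R^{a-d}$. There are $\epsilon,R_0,C>0$ such that the following holds for all integers $R\geq R_0$. Let $\cT_R$ be the set of complex interactions $\fh$ with $h_r=0$ for $r>R$ and
\[
\|\Re\fh-\fu^{\leq R}\|_c<\epsilon\,,\qquad\|\Im\fh\|_c<\epsilon R^{-(d-a)/2}\,.
\]
\begin{enumerate}[(a)]
\item\label{it:marg} Each real $\fh\in\cT_R$ has a unique Gibbs measure $\mu_\fh$. For all disjoint finite $A,D\subset\Z^d$ and $\tau\in\scS^D$, the vector $\mu_\fh(\sigma_A=\cdot\mid\sigma_D=\tau)$ extends holomorphically to $\fh\in\cT_R$, with $\ell_1$-norm at most $e^{\kappa_R|A|}$.
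\item\label{it:press} The pressure extends holomorphically to $\cT_R$, and $|P|\leq C$ there.
\end{enumerate}
\end{proposition}

The set $\cT_R$ is a convex domain in a finite-dimensional complex space, and a holomorphic function on it is determined by its values at real points. The constant $\kappa_R$ is chosen so that
\begin{equation}\label{eq:kappa}
\kappa_R|B_r|\leq c'r^a\qquad\mbox{for $1\leq r\leq3R$}\,.
\end{equation}

\begin{proof}
Write $\kappa=\kappa_R$. Let $m\in(0,1]$ be a lower bound on all single-site conditional probabilities of all real interactions with $\|\fh\|_c\leq\|\fu\|_c+1$. We will choose a large integer $L$, then a small $\vartheta\in(0,1]$, then a small $\epsilon_1\leq\frac12$ and a large $R_0\geq L$, and finally $\epsilon\leq\epsilon_1$.

\smallskip\noindent\textbf{Step 1.} \emph{(Decomposition by range.)}
Let $\cU\supset\cT_R$ be the set of complex $\fh$ with $h_r=0$ for $r>R$ and $\|\fh-\fu^{\leq R}\|_c<2\epsilon_1$. Given $L$ and $\vartheta$, we choose $\epsilon_1$ and $R_0$ so that
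\begin{equation}\label{eq:theta}
|B_L|\sum_{r\geq0}|B_r|\,\|h_r-u_r\|_\infty\leq\vartheta\quad\mbox{for all $\fh\in\cU$}\,,\qquad\mbox{and}\qquad\kappa|B_{2L}|\leq1\,.
\end{equation}
Fix a site $x$, a finite $D\not\ni x$ and $\tau\in\scS^D$, and let $V:=B(x,L)\setminus D$. For a configuration $\sigma$ with $\sigma_D=\tau$, let $\sigma^{[r]}$ equal $\sigma$ on $B(x,r)$ and a fixed reference spin elsewhere. Define
\[
\pi_r(\sigma):=\mbox{the marginal at $x$ of }\mu_V^{\sigma^{[r]},\fh}\qquad(r\geq L)\,.
\]
By \eqref{eq:lip} and \eqref{eq:theta}, this vector is holomorphic in $\fh\in\cU$ and has norm at most $2$. Given $\tau$, it depends only on the spins in $A_r:=B(x,r)\setminus(D\cup V)$. Note that $A_L=\emptyset$. Since $3R\geq L+2R$, the vector $\pi_{3R}(\sigma)$ is the marginal at $x$ of $\mu_V^{\sigma,\fh}$.

Put $\Delta_{2L}:=\pi_{2L}-\pi_L$, and $\Delta_r:=\pi_r-\pi_{r-1}$ for $2L<r\leq3R$. We claim that, for large $L$,
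\begin{equation}\label{eq:Delta}
\|\Delta_r\|_1\leq\frac m2\lambda_r\,,\qquad\mbox{where}\quad\lambda_{2L}:=\frac2m\big(\fm_\fu(L)+12\vartheta\big)\,,\quad\lambda_r:=e^{-2c'r^a}\ \ (r>2L)\,.
\end{equation}
For $r=2L$, this follows on replacing $\fh$ by $\fu$ in both $\pi_{2L}$ and $\pi_L$, at a cost of $6\vartheta$ each. For $r>2L$, a ball that meets both $V$ and the complement of $B(x,r-1)$ has radius at least $r/4$. Hence \eqref{eq:lip} gives
\[
\|\Delta_r\|_1\leq12\,(\|\fu\|_c+1)\,|B_L|\sum_{k\geq r/4}|B_k|e^{-ck^a}\leq Cr^de^{-3c'r^a}\,,
\]
with $C$ independent of $L$, and \eqref{eq:Delta} follows.

Since $L^d\fm_\fu(L)\to0$, we may choose $L$ and then $\vartheta$ so that
\[
e\,\lambda_{2L}|B_{2L}|+\sum_{r>2L}|B_r|e^{-c'r^a}\leq\tfrac12\,.
\]
Let $\lambda_L:=1-\sum_{r=2L}^{3R}\lambda_r\geq\frac12$. From now on, sums over $r$ range over $\{L\}\cup\{2L,\ldots,3R\}$. The inequality $e^y\leq1+ye^y$, with \eqref{eq:kappa} and \eqref{eq:theta}, gives
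\begin{equation}\label{eq:moment}
\sum_r\lambda_re^{\kappa|A_r|}\leq1+\frac\kappa2\leq e^{\kappa/2}\,,\qquad\mbox{and in particular}\qquad\sum_r\lambda_r|A_r|\leq\frac12\,.
\end{equation}
Finally let $p_L:=\pi_L$, and $p_r:=\pi_L+\Delta_r/\lambda_r$ for $r\geq2L$, so that $\pi_{3R}=\sum_r\lambda_rp_r$. We write $p_r(\eta)$ for the value when $\sigma_{A_r}=\eta$. Each $p_r(\eta)$ is holomorphic on $\cU$, its entries sum to $1$, and its norm is at most $3$. For real $\fh$, its entries are at least $m/2$.

\smallskip\noindent\textbf{Step 2.} \emph{(The loss is quadratic.)}
Let $\fh\in\cT_R$, and let $p$ and $q$ be the values of $p_r(\eta)$ at $\fh$ and at $\Re\fh$. We have $\Re\fh+\zeta\Im\fh\in\cU$ whenever $|\zeta|\,\|\Im\fh\|_c<\epsilon_1$. The Schwarz lemma thus gives $\|p-q\|_1\leq6\|\Im\fh\|_c/\epsilon_1$. As $q$ is a probability vector and the entries of $p-q$ sum to zero, Cauchy--Schwarz yields
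\begin{equation}\label{eq:quadratic}
\|p\|_1^2\leq\sum_{i\in\scS}\frac{|p_i|^2}{q_i}=1+\sum_{i\in\scS}\frac{|p_i-q_i|^2}{q_i}\leq1+\frac{72\,\epsilon^2}{m\,\epsilon_1^2}R^{a-d}\leq e^\kappa\,,
\end{equation}
provided that $\epsilon$ is small enough, independently of $R$.

\smallskip\noindent\textbf{Step 3.} \emph{(The recursion.)}
A \emph{family} $\nu$ assigns to each triple $(x,D,\tau)$ as above a vector $\nu_x(\cdot\mid\tau)\in\C^\scS$. Let $\|\nu\|$ be the supremum of the $\ell_1$-norms of these vectors. For $A=\{x_1,\ldots,x_n\}$ disjoint from $D$ and listed in lexicographic order, set
\[
\nu_A(\eta\mid\tau):=\prod_{i=1}^n\nu_{x_i}(\eta_{x_i}\mid\tau,\eta_{x_1},\ldots,\eta_{x_{i-1}})\,.
\]
Then $\|\nu_A(\cdot\mid\tau)\|_1\leq\|\nu\|^{|A|}$. If $\nu,\nu'$ consist of probability vectors, telescoping gives $\|\nu_A(\cdot\mid\tau)-\nu'_A(\cdot\mid\tau)\|_1\leq|A|\,\|\nu-\nu'\|$. Define
\[
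(T_\fh\nu)_x(\cdot\mid\tau):=\sum_r\lambda_r\sum_{\eta\in\scS^{A_r}}\nu_{A_r}(\eta\mid\tau)\,p_r(\eta)\,.
\]
Suppose first that $\fh$ is real. Then $T_\fh$ preserves families of probability vectors, and by \eqref{eq:moment} it contracts distances between them by a factor $\frac12$. If $\mu$ is any Gibbs measure of $\fh$, the DLR equation in $V$ reads $\mu(\sigma_x=\cdot\mid\sigma_D=\tau)=\mu(\pi_{3R}\mid\sigma_D=\tau)$. This says that the conditional marginals of $\mu$ form a fixed point of $T_\fh$. Hence $\mu$ is unique, and the iterates $T_\fh^n\nu^0$ of the uniform family $\nu^0$ converge to its conditional marginals.

For any $\fh\in\cT_R$, if $\|\nu\|\leq e^\kappa$ then \eqref{eq:moment} and \eqref{eq:quadratic} give $\|T_\fh\nu\|\leq e^{\kappa/2}e^{\kappa/2}=e^\kappa$. The iterates $T_\fh^n\nu^0$ are therefore holomorphic and bounded by $e^\kappa$ on $\cT_R$, and they converge at real points. By Montel's theorem they converge on $\cT_R$ to a holomorphic family of norm at most $e^\kappa$. Together with the product formula above, this proves \ref{it:marg}.

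For \ref{it:press}, let $\fh_t:=(1-t)\fu^{\leq R}+t\fh$. For real $\fh$, Fact~\ref{fact:pressure} gives
\[
P(\fh)=P(\fu^{\leq R})+\int_0^1\sum_{r=0}^R\mu_{\fh_t}(h_r-u_r)\,dt\,.
\]
By \ref{it:marg}, the right-hand side is holomorphic on $\cT_R$. The integrand is at most $2\epsilon\sum_{r\leq R}e^{-cr^a+\kappa|B_r|}$ in modulus, which is bounded uniformly in $R$ by \eqref{eq:kappa}.
\end{proof}

\subsection{Proof that \ref{it:system} implies \ref{it:function}}
Fix $\beta_0\in[-1,1]$, and take $c$ with $\|\fu\|_c,\|\fg\|_c<\infty$. Apply Proposition~\ref{prop:tube} to $\fu+\beta_0\fg$. There is then $\rho>0$ such that, for all $R\geq R_0$, the function $P_R(z):=P(\fu^{\leq R}+z\fg^{\leq R})$ is holomorphic and bounded by $C$ on
\[
|\Re z-\beta_0|<\rho\,,\qquad|\Im z|<\rho R^{-(d-a)/2}\,.
\]
At real points of this rectangle, $|P_{2R}-P_R|\leq Ce^{-cR^a/2}$ by Fact~\ref{fact:pressure}. We apply Fact~\ref{fact:two} in disks of radius $\rho_R:=\frac\rho4(2R)^{-(d-a)/2}$ centered on the real axis. It shows that $|P_{2R}-P_R|\leq Ce^{-cR^a/4}$ when $|\Re z-\beta_0|\leq3\rho/4$ and $|\Im z|\leq\rho_R/4$. For real $\beta$ with $|\beta-\beta_0|\leq\rho/2$, Cauchy's estimate gives
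\[
\big|(P_{2R}-P_R)^{(k)}(\beta)\big|\leq C^{k+1}k!\,(R^a)^{k(s-1)}e^{-cR^a/4}\leq C_1^{k+1}(k!)^s\,e^{-cR^a/8}\,.
\]
Here we used $(d-a)/2=a(s-1)$, and $y^k\leq k!\,e^y$ with $y=cR^a/(8(s-1))$. Summing over $R=2^jR_0$ shows that $F$ is Gevrey of order $s$ near $\beta_0$. By compactness it is Gevrey of order $s$ on $[-1,1]$. Clearly $F(0)=0$, and the dichotomy in \ref{it:function} follows from Lemma~\ref{lem:convex}. \qed

\section{Proof of Theorem~\ref{thm:main}: realization}\label{sec:realization}

For $\rho>0$ and $A\geq1$, let $I_\rho:=[-1-\rho,1+\rho]$ and
\[
\|h\|_{\rho,A}:=\sup_{k\geq0}\ \sup_{I_\rho}\frac{|h^{(k)}|}{A^k(k!)^s}\,.
\]
The core of the construction is that every small Gevrey perturbation of the free energy of independent coins can be realized exactly.

\begin{proposition}\label{prop:local}
For all $\theta\in(0,1]$, $\rho>0$ and $A\geq1$ there is $\eta>0$ with the following property. Let $h:I_\rho\to\R$ satisfy $h(0)=0$ and $\|h\|_{\rho,A}\leq\eta$. Then, for $\scS=\{0,1\}^2$ and $\fu=0$, there is a tilt $\fg$ satisfying \eqref{eq:decay} and \eqref{eq:uniform-mixing} such that
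\[
F(\beta)=\log\frac{1+e^{\theta\beta}}2+h(\beta)\qquad\mbox{for all $\beta\in[-1,1]$}\,.
\]
\end{proposition}

We work on the rectangles $U_t:=\{z\in\C:|\Re z|<1+t,\ |\Im z|<t\}$. A holomorphic function on $U_t$ is called \emph{real} if it is real at real points. The following standard approximation lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:approx}
There are $C_1,c_1>0$, depending on $\rho$ and $A$, such that the following holds for $h$ as in Proposition~\ref{prop:local}. There are real entire functions $h_t$, $0<t\leq1$, with $h_t(0)=0$ and $h_t\to h$ on $[-1,1]$ as $t\to0$, such that
\[
|h_t|\leq C_1\eta\ \mbox{ on $U_t$}\,,\qquad|h_{t'}-h_t|\leq C_1\eta\,\exp\big(-c_1t^{-1/(s-1)}\big)\ \mbox{ on $U_{t'}$ for $t'<t$}\,.
\]
\end{lemma}

\subsection{Reading a function off coins}
For $G:\{0,1\}^n\to\C$, write $|\omega|=\sum_i\omega_i$ and
\[
\E_z[G]:=(1+e^{\theta z})^{-n}\sum_{\omega\in\{0,1\}^n}G(\omega)\,e^{\theta z|\omega|}\,.
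\]

\begin{lemma}\label{lem:coins}
There are $C_0\geq1$ and $c_0>0$, depending only on $\theta$, such that the following holds. Let $t\leq1$, $nt^2\geq1$ and $0<\delta\leq t/(C_0n)$. Let $w$ be a real holomorphic function on $U_t$ with $w(0)=0$ and $|w|\leq\delta^2$. Then there is $G:\{0,1\}^n\to\{\pm\delta\}$ such that the principal logarithm $\log\E_z[e^{zG}]$ is holomorphic on $U_{t/C_0}$ and
\[
\big|\log\E_z[e^{zG}]-w(z)\big|\leq e^{-c_0nt^2}\qquad\mbox{for all $z\in U_{t/C_0}$}\,.
\]
\end{lemma}

\begin{proof}
Constants $C,c>0$ in this proof depend only on $\theta$. We first prove a linear statement. If $\Phi$ is a real holomorphic function on $U_t$ with $|\Phi|\leq1$, then there are real $b_0,\ldots,b_n$ with
\begin{equation}\label{eq:linear}
|b_k|\leq n+1\,,\qquad\big|\E_z[b_{|\omega|}]-\Phi(z)\big|\leq Cn\,e^{-cnt^2}\quad\mbox{on $U_{t/C}$}\,.
\end{equation}
Let $\varrho:=\theta t/3$ and $\Psi(\zeta):=\Phi(\zeta/\theta)(1+e^\zeta)^n$. This function is holomorphic near the closed rectangle $\mathcal R:=\{|\Re\zeta|\leq\theta+2\varrho,\ |\Im\zeta|\leq\varrho\}$. Put $q(x):=e^x/(1+e^x)$ and $\phi_k(x):=(1+e^x)^ne^{-kx}$. For $|x|\leq2$ and $|y|\leq1$,
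\begin{equation}\label{eq:modulus}
e^{-Cy^2}\leq\frac{|1+e^{x+iy}|}{1+e^x}\leq e^{-cy^2}\,,\qquad(\log\phi_k)'(x)=nq(x)-k\,,\qquad(\log\phi_k)''(x)\geq cn\,.
\end{equation}
Let $k_1:=\lceil nq(-\theta-2\varrho)\rceil$ and $k_2:=\lfloor nq(\theta+2\varrho)\rfloor$. For $k_1\leq k\leq k_2$, the minimizer $x_k:=q^{-1}(k/n)$ of $\phi_k$ lies in $\mathcal R$. For these $k$ we set
\[
J_k(x):=\frac1{2\pi i}\int_{x-i\varrho}^{x+i\varrho}\Psi(\zeta)e^{-k\zeta}\,d\zeta\,,\qquad b_k:=J_k(x_k)\Big/\binom nk\,,
\]
and we set $b_k:=0$ for the other $k$. These numbers are real because $\Phi$ is. The mode of a binomial law has probability at least $1/(n+1)$, so $\phi_k(x_k)\leq(n+1)\binom nk$, and hence $|b_k|\leq n+1$.

Let $x$ be real with $|x|\leq\theta+\varrho$. Between $x_k$ and $x$ we have $\phi_k\leq\phi_k(x)$. Cauchy's theorem and \eqref{eq:modulus} thus give $|J_k(x)-J_k(x_k)|\leq Ce^{-cn\varrho^2}\phi_k(x)$. It follows that
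\begin{equation}\label{eq:shift}
\Big|\E_{x/\theta}[b_{|\omega|}]-(1+e^x)^{-n}\sum_{k=k_1}^{k_2}J_k(x)e^{kx}\Big|\leq Cn\,e^{-cn\varrho^2}\,.
\end{equation}
Let $\Gamma_+$ and $\Gamma_-$ be the parts of the positively oriented boundary of $\mathcal R$ to the right and to the left of $x$. We move the vertical contour to $\Gamma_+$, sum the geometric series, and apply the residue theorem at $\zeta=x$. This gives
\[
\sum_{k=k_1}^{k_2}J_k(x)e^{kx}=\Psi(x)-\frac1{2\pi i}\int_{\Gamma_-}\frac{\Psi(\zeta)e^{k_1(x-\zeta)}}{1-e^{x-\zeta}}\,d\zeta-\frac1{2\pi i}\int_{\Gamma_+}\frac{\Psi(\zeta)e^{(k_2+1)(x-\zeta)}}{1-e^{x-\zeta}}\,d\zeta\,.
\]
The denominators are at least $c\varrho\geq c/n$ in modulus. On $\Gamma_+$, with $k=k_2+1$, the numerator is at most
\[
(1+e^x)^n\,e^{-cn(\Im\zeta)^2}\,\frac{\phi_k(\Re\zeta)}{\phi_k(x)}\leq(1+e^x)^ne^{-cn\varrho^2}\,.
\]
Indeed, by \eqref{eq:modulus} the function $\phi_k$ decreases on $[x,\theta+2\varrho]$, and it drops by a factor of at least $e^{cn\varrho^2}$ over this interval. The same argument applies on $\Gamma_-$ with $k=k_1-1$, at the cost of a factor $|e^{x-\zeta}|\leq e^4$. With \eqref{eq:shift}, this proves the error bound in \eqref{eq:linear} for real $z$ with $|z|\leq1+t/3$.

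On all of $U_t$ we have $|\E_z[b_{|\omega|}]|\leq(n+1)e^{Cnt^2}$ by \eqref{eq:modulus}. Applying Fact~\ref{fact:two} in the disks of radius $t/6$ centered on $[-1-t/6,1+t/6]$ now gives \eqref{eq:linear}.

Next, let
\[
\Phi(z):=\frac{e^{w(z)}-\cosh(\delta z)}{\sinh(\delta z)}\,.
\]
The numerator is at most $C\delta^2$ in modulus and vanishes at $0$. So $\Phi$ is holomorphic on $U_t$, and $|\Phi|\leq C\delta/t$ by the Schwarz lemma. If $C_0$ is large, \eqref{eq:linear} provides $b_k\in[-1,1]$ with $|\E_z[b_{|\omega|}]-\Phi(z)|\leq e^{-cnt^2}$ on $U_{t/C_0}$. Choose $X:\{0,1\}^n\to\{\pm1\}$ with $|\sum_{|\omega|=k}X(\omega)-\binom nkb_k|\leq2$ for every $k$. On $U_{t/C_0}$, both $|q(\theta z)|$ and $|1-q(\theta z)|$ are at most $0.9$. Hence $|\E_z[X]-\E_z[b_{|\omega|}]|\leq2(n+1)(0.9)^n$ there. For $G:=\delta X$ we obtain
\[
\big|\E_z[e^{zG}]-e^{w(z)}\big|=|\sinh(\delta z)|\,\big|\E_z[X]-\Phi(z)\big|\leq C\delta n\,e^{-cnt^2}\leq\tfrac1{10}e^{-cnt^2}\,.
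\]
As $|w|\leq\frac1{10}$ for large $C_0$, taking logarithms proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:local}}
Fix an integer $M\geq2$ with $M^{(d-a)/2}\geq2C_0$, and let $\alpha:=\min(c_0,c_1,1)/(8M^a)$. For a large integer $r_0$ and $j\geq0$, define
\[
r_j:=r_0M^j\,,\qquad n_j:=r_j^d\,,\qquad t_j:=r_j^{-(d-a)/2}\,,\qquad N_j:=\alpha r_j^a\,,\qquad\delta_j:=e^{-N_j}\,.
\]
These choices give $n_jt_j^2=t_j^{-1/(s-1)}=r_j^a$, as well as
\begin{equation}\label{eq:scales}
2t_{j+1}\leq t_j/C_0\,,\qquad e^{-c_0r_j^a}\leq\delta_{j+1}^8\,,\qquad e^{-c_1r_j^a}\leq\delta_{j+1}^8\,.
\end{equation}
Taking $r_0$ large makes any fixed positive power of $\delta_j$ smaller than any fixed negative power of $r_j$, for all $j$ at once. We use this repeatedly. The constant $\eta$ is chosen last, so that $C_1\eta\leq\delta_0^7$.

\smallskip\noindent\textbf{Step 1.} \emph{(Flags, and the form of the tilt.)}
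Write a spin as $(\omega_x,\xi_x)\in\{0,1\}^2$. Let $\ell_j$ be the largest integer with $|B_{\ell_j+1}|\leq N_j$. For large $r_0$, the $\ell_j$ are strictly increasing, $\ell_j<r_j$, and $|B_{\ell_j}|\geq N_j/2$.

Call $(x,j)$ a \emph{flag of level $j$} if $\xi=0$ on its \emph{core} $B(x,\ell_j)$ and $\xi=1$ on the rest of $B(x,\ell_j+1)$. A core is a connected component of $\{\xi=0\}$ and determines its flag, so distinct flags have disjoint cores. The \emph{territory} of the flag is $B(x,r_j)$. A site of the territory is \emph{free} if it lies in the territory of no other flag of level at most $j$. The flag is \emph{active} if it has at least $n_j$ free sites, and its \emph{sample} is then the first $n_j$ of them in lexicographic order.

Whether $(x,j)$ is an active flag, and its sample, are determined by $\xi$ on $B(x,3r_j)$. Distinct active flags have disjoint samples. Indeed, if their levels are $i\leq j$, the sample of the second avoids the territory of the first.

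Given functions $G_j:\{0,1\}^{n_j}\to\{\pm\delta_j\}$, to be chosen below, define
\[
g_0:=\theta\omega_0\,,\qquad g_{3r_j}:=\one\{(0,j)\mbox{ is an active flag}\}\;G_j(\mbox{$\omega$ restricted to its sample})\,,
\]
and $g_r:=0$ for all other $r$. As $\|g_{3r_j}\|_\infty\leq e^{-\alpha r_j^a}$, this tilt satisfies \eqref{eq:decay}. For large $r_0$ it also satisfies \eqref{eq:uniform-mixing}, by Fact~\ref{fact:dobrushin} with $c=\alpha/12$.

For $v=(v_0,\ldots,v_j)$, let $\fh^v$ be the interaction on the spins $\xi$ alone whose term of radius $3r_i$ is $v_i\one\{(0,i)\mbox{ is an active flag}\}$ for $i\leq j$, and whose other terms vanish. Let $\Pi_j(v):=P(\fh^v)-\log2$, and $\Pi_{-1}:=0$. Since samples are disjoint, the sum over $\omega$ for a fixed $\xi$ factorizes in every finite volume. Therefore the free energy of $\fg^{\leq3r_j}$ is exactly
\begin{equation}\label{eq:factor}
\log\frac{1+e^{\theta\beta}}2+\Pi_j\big(v_0(\beta),\ldots,v_j(\beta)\big)\,,\qquad\mbox{where}\quad v_i(z):=\log\E_z[e^{zG_i}]\,.
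\end{equation}

\smallskip\noindent\textbf{Step 2.} \emph{(Flags are rarely inactive.)}
Let
\[
T_j(\epsilon):=\big\{v\in\C^{j+1}:\ |\Re v_i|<\epsilon\sqrt{\delta_i}\,,\ \ |\Im v_i|<\epsilon\,t_j\sqrt{\delta_i}\ \mbox{ for all $i\leq j$}\big\}\,.
\]
For $c=3^{-a}\alpha/2$ we have $\|\fh^v\|_c\leq\max_i|v_i|/\sqrt{\delta_i}$. We apply Proposition~\ref{prop:tube} with this $c$, with $\fu=0$ and with $R=3r_j$. There is $\epsilon_0>0$, independent of $r_0$ and $j$, such that $\fh^v\in\cT_R$ for $v\in T_j(\epsilon_0)$. Decreasing $\epsilon_0$, we may assume that for real $v\in T_j(\epsilon_0)$ all single-site conditional probabilities of the Gibbs measure $\mu_v$ lie in $[0.4,0.6]$. We claim that for such $v$,
\begin{equation}\label{eq:inactive}
Y(v):=\mu_v\big((0,j)\mbox{ is inactive}\bigm|(0,j)\mbox{ is a flag}\big)\leq e^{-c_2N_j}\,,\qquad c_2:=3^{-d}/40\,.
\end{equation}
Let $X_i$ be the number of flags of level $i$ centered in $B_{2r_j}$, other than $(0,j)$. If $(0,j)$ is an inactive flag, then $\sum_{i\leq j}X_i|B_{r_i}|>|B_{r_j}|-n_j\geq r_j^d$. So for some $i\leq j$,
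\[
X_i\geq m_i:=\Big\lceil\frac{2^{-i}+2^{i-j}}4\cdot\frac{r_j^d}{|B_{r_i}|}\Big\rceil\,.
\]
The cores of these flags are disjoint from each other and from $B_{\ell_j+1}$. Hence $m_i$ given flags of level $i$ occur with conditional probability at most $0.6^{m_iN_i/2}\leq e^{-m_iN_i/4}$. The conditional probability that $X_i\geq m_i$ is thus at most
\[
\Big(\frac{e|B_{2r_j}|}{m_i}\,e^{-N_i/4}\Big)^{m_i}\leq\big(4e\,5^d\,2^i|B_{r_i}|\,e^{-N_i/4}\big)^{m_i}\leq e^{-m_iN_i/8}\,.
\]
Since $M^{d-a}\geq2$, we also have $m_iN_i\geq\frac14\,3^{-d}(M^{d-a}/2)^{j-i}N_j\geq\frac14\,3^{-d}N_j$. Summing over $i\leq j$ gives \eqref{eq:inactive}.

\smallskip\noindent\textbf{Step 3.} \emph{(The derivative in the last variable.)}
We claim that there is $\epsilon>0$, independent of $r_0$ and $j$, such that
\begin{equation}\label{eq:derivative}
\delta_j^2\leq\Big|\frac{\partial\Pi_j}{\partial v_j}\Big|\leq2\qquad\mbox{on $T_j(\epsilon)$}\,.
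\end{equation}
For real $v$, this derivative is the probability that $(0,j)$ is an active flag, by Fact~\ref{fact:pressure}. It is therefore the product of $1-Y(v)$ and at most $N_j$ single-site conditional probabilities, one for each site of $B_{\ell_j+1}$. By Proposition~\ref{prop:tube}, all these factors extend holomorphically to $T_j(\epsilon_0)$, and the product formula remains valid there. The extended single-site factors are bounded by $e^{\kappa_R}\leq2$. Also $|Y|\leq e^{\kappa_R|B_R|}\leq e^{N_j}$, by \eqref{eq:kappa}.

Let $0<\gamma\leq1/100$ and $v\in T_j(\gamma\epsilon_0)$. The map $\zeta\mapsto\Re v+\zeta\Im v/(2\gamma)$ sends the unit disk into $T_j(\epsilon_0)$. It sends real points to real points, and $2\gamma i$ to $v$. By the Schwarz lemma, each single-site factor at $v$ is within $8\gamma$ of its value at $\Re v$, so its modulus lies in $[\frac14,1]$. By Fact~\ref{fact:two} and \eqref{eq:inactive},
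\[
|Y(v)|\leq\exp\big(-(1-4\gamma)c_2N_j+4\gamma N_j\big)\leq\tfrac12\,,
\]
if $\gamma$ is small in terms of $d$ and $r_0$ is large. The modulus of the derivative thus lies between $\frac124^{-N_j}$ and $\frac32$. This proves \eqref{eq:derivative} with $\epsilon=\gamma\epsilon_0$.

\smallskip\noindent\textbf{Step 4.} \emph{(Iteration.)}
We choose $G_0,G_1,\ldots$ in turn so that $v_j$ is holomorphic on $U_{2t_{j+1}}$ and
\begin{equation}\label{eq:induction}
|v_j|\leq\delta_j^2\ \mbox{ on $U_{2t_{j+1}}$}\,,\qquad\big|\Pi_j(v_0(z),\ldots,v_j(z))-h_{t_j}(z)\big|\leq\delta_{j+1}^7\ \mbox{ on $U_{t_{j+1}}$}\,,
\end{equation}
where $h_t$ is given by Lemma~\ref{lem:approx}. Suppose that this holds for all $i<j$, and write $v_{<j}=(v_0,\ldots,v_{j-1})$. Each $v_i$ is real and vanishes at $0$. By Cauchy's estimate, $|v_i'|\leq\delta_i^2/t_{i+1}$ on $U_{t_{i+1}}\supset U_{t_j}$, so $|\Im v_i|\leq t_j\delta_i^2/t_{i+1}$ on $U_{t_j}$. For large $r_0$ it follows that
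\[
(v_{<j}(z),w)\in T_j(\epsilon)\qquad\mbox{for all $z\in U_{t_j}$ and $|w|\leq\delta_j$}\,.
\]
We have $\Pi_j(\cdot,0)=\Pi_{j-1}$ at real points, hence also on the corresponding slice of $T_j(\epsilon)$. The residual
\[
e(z):=h_{t_j}(z)-\Pi_j(v_{<j}(z),0)
\]
therefore satisfies $e(0)=0$ and $|e|\leq2\delta_j^7$ on $U_{t_j}$. For $j=0$ this bound is the choice of $\eta$. For $j\geq1$ it follows from \eqref{eq:induction} at $j-1$, Lemma~\ref{lem:approx} and \eqref{eq:scales}.

Fix $z\in U_{t_j}$, and let $Q(w):=\Pi_j(v_{<j}(z),w)-\Pi_j(v_{<j}(z),0)$. By \eqref{eq:derivative} and the Schwarz lemma applied to $Q'$, we have $|Q(w)-Q'(0)w|\leq2|w|^2/\delta_j$ for $|w|\leq\delta_j$. On the circle $|w|=\delta_j^4$ this gives
\[
|Q(w)-e(z)-Q'(0)w|\leq4\delta_j^7<\delta_j^6\leq|Q'(0)w|\,.
\]
By Rouch\'e's theorem, there is a unique $w=w(z)$ with $|w|<\delta_j^4$ and
\[
\Pi_j(v_{<j}(z),w(z))=h_{t_j}(z)\,.
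\]
It is holomorphic in $z$ by the implicit function theorem. By uniqueness, it is real and $w(0)=0$.

Now apply Lemma~\ref{lem:coins} to $w$, with parameters $n_j,t_j,\delta_j$. By \eqref{eq:scales}, it yields $G_j$ such that $|v_j-w|\leq\delta_{j+1}^8$ on $U_{2t_{j+1}}$. Hence $|v_j|\leq\delta_j^2$ there. By \eqref{eq:derivative}, replacing $w$ by $v_j$ changes $\Pi_j$ by at most $2\delta_{j+1}^8\leq\delta_{j+1}^7$. This proves \eqref{eq:induction} for $j$.

Finally, let $j\to\infty$ in \eqref{eq:factor}. By Fact~\ref{fact:pressure} the limit is $F(\beta)$. By \eqref{eq:induction}, the second term tends to $h(\beta)$ for $\beta\in[-1,1]$. \qed

\subsection{Proof that \ref{it:function} implies \ref{it:system}}
It remains to come within distance $\eta$ of a general target. We do so using independent one-dimensional chains.

\begin{lemma}\label{lem:chain}
Let $K,q\geq1$ be integers, $y\in\R$ and $\rho>0$. There are systems indexed by $J>0$, each having a nearest-neighbor base and a single-site tilt and satisfying \eqref{eq:uniform-mixing}, with the following property. For large $J$ their free energies are holomorphic on a fixed complex neighborhood of $I_\rho$, and as $J\to\infty$ they converge uniformly there to
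\[
\frac1q\log\frac{1+e^{K(\beta-y)}}{1+e^{-Ky}}\,.
\]
\end{lemma}

\begin{proof}
Take spins $(k_x,\omega_x)\in\Z/q\Z\times\{0,1\}$. The terms of the base and of the tilt at $x$ are, respectively,
\[
-J\,\one\{k_{x+e_1}\neq k_x+1\}-Ky\,\omega_x\one\{k_x=0\}\qquad\mbox{and}\qquad K\omega_x\one\{k_x=0\}\,.
\]
Lines parallel to $e_1$ do not interact. Each carries a finite-state Markov chain with positive weights, so Doeblin's argument gives \eqref{eq:uniform-mixing}, with constants depending on $J$.

After summing over $\omega$, the transfer matrix is $D(\beta)\big(S+e^{-J}(E-S)\big)$. Here $S$ is the cyclic shift, $E$ is the all-ones matrix, and $D(\beta)=\operatorname{diag}(1+e^{K(\beta-y)},2,\ldots,2)$. At $e^{-J}=0$ and for real $\beta$, its eigenvalues are the $q$ distinct $q$-th roots of $2^{q-1}(1+e^{K(\beta-y)})$. The positive root is simple, so it continues to an eigenvalue $\lambda(\beta,e^{-J})$ that is jointly holomorphic near $I_\rho\times\{0\}$. For real $\beta$ and large $J$, all other eigenvalues stay away from the positive axis, so $\lambda$ is the Perron eigenvalue. The free energy is $\log\lambda(\beta,e^{-J})-\log\lambda(0,e^{-J})$, and the lemma follows.
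\end{proof}

Let $f$ satisfy \ref{it:function}. A linear $f$ is realized by a constant tilt, so assume that $f''>0$. Choose $\rho>0$ and $\theta\in(0,1]$ so that
\[
f_1(\beta):=f(\beta)-\log\frac{1+e^{\theta\beta}}2
\]
is Gevrey of order $s$ on $I_{2\rho}$, with $f_1''>0$ there. Since $s>1$, there are nonnegative Gevrey cutoff functions of order $s$ \cite[\S1.4]{Rodino}. Multiplying $f_1''$ by one of them, we obtain a compactly supported $\varphi\geq0$ with $\varphi=f_1''$ on $I_\rho$. It satisfies $|\varphi^{(k)}|\leq C(A/2)^k(k!)^s$ on $\R$ for some $A\geq1$. Let $\eta$ be given by Proposition~\ref{prop:local} for $\theta,\rho,A$.

We approximate $\varphi$ in the norm $\|\cdot\|_{\rho,A}$ in three stages. Note that, by Cauchy's estimate and $s>1$, uniform convergence of holomorphic functions on any fixed complex neighborhood of $I_\rho$ implies convergence in this norm.
\begin{enumerate}[(1)]
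\item The functions $p_K(x):=Ke^{Kx}/(1+e^{Kx})^2$ form an approximate identity. Each derivative of $p_K*\varphi$ converges uniformly to that of $\varphi$, and the $k$-th derivative contributes at most $2C2^{-k}$ to the norm of the difference. Hence $p_K*\varphi\to\varphi$ as $K\to\infty$.
\item Fix $K$. The measure $\varphi(y)\,dy$ is a weak limit of finite sums $\frac1m\sum_i\delta_{y_i}$, with $m$ a positive integer and the $y_i$ in the support of $\varphi$. The corresponding sums $\frac1m\sum_ip_K(\cdot-y_i)$ converge to $p_K*\varphi$, locally uniformly on $\{|\Im z|<\pi/K\}$.
\item Each term $\frac1mp_K(\cdot-y_i)$ is the second derivative of the limit in Lemma~\ref{lem:chain} with $q=mK$ and $y=y_i$.
\end{enumerate}
When finitely many systems are placed independently on a product spin space, their free energies add and \eqref{eq:uniform-mixing} is preserved. We thus obtain a system with a nearest-neighbor base, satisfying \eqref{eq:uniform-mixing}, whose free energy $F_0$ makes $\|f_1''-F_0''\|_{\rho,A}$ as small as we wish. Put
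\[
b:=(f_1-F_0)'(0)\,,\qquad h(\beta):=f_1(\beta)-F_0(\beta)-b\beta\,.
\]
Since $h(0)=h'(0)=0$, we have $\|h\|_{\rho,A}\leq(1+\rho)^2\|h''\|_{\rho,A}$, and we may arrange that this is at most $\eta$. Take the product of this system with the one that Proposition~\ref{prop:local} provides for $h$, and add the constant $b$ to $g_0$. The resulting system has free energy $f$ on $[-1,1]$, has a nearest-neighbor base, and satisfies \eqref{eq:uniform-mixing}. This completes the proof of Theorem~\ref{thm:main}. \qed

\section{Proof of Theorem~\ref{thm:generic}}\label{sec:generic}

Write $F_\fg$ for the free energy of the tilt $\fg$. For a nondegenerate compact interval $J\not\ni0$ with rational endpoints and an integer $A\geq1$, let
\[
\mathcal E_{J,A}:=\big\{\fg:\ F_\fg\mbox{ is smooth on $J$, and }|F_\fg^{(k)}|\leq A^{k+1}k!\mbox{ on $J$ for all $k\geq0$}\big\}\,.
\]
If $F_\fg$ is analytic at some point, then $\fg$ lies in one of these countably many sets. Each of them is closed, by Fact~\ref{fact:pressure} and the Arzel\`a--Ascoli theorem. It remains to show that each has empty interior.

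Suppose instead that $\mathcal E_{J,A}$ contains the closed ball of radius $\eta>0$ about $\fg$. Trivial tilts form a proper linear subspace, since the pair interaction $\one\{\sigma_0=\sigma_{e_1}\}$ is not trivial. So we may assume that $\fg$ is not trivial, and then $F:=F_\fg$ is strictly convex by Lemma~\ref{lem:convex}. Write $J=[\beta_1,\beta_3]$, and fix $\beta_1<\beta_2<\beta_*<\beta_3$. For large $r$, define the event
\[
E_r:=\big\{\cH^\fg_{B_r}\geq|B_r|\,F'(\beta_*)\big\}\,.
\]
Let $\fe$ be the interaction whose only nonzero term is $e_r=\one_{E_r}$, and let $\delta:=\eta e^{-cr^a}$. Then $\fg+\delta\fe\in\mathcal E_{J,A}$. By Fact~\ref{fact:pressure},
\begin{equation}\label{eq:D}
D_r(\beta):=F_{\fg+\delta\fe}(\beta)-F(\beta)=\beta\int_0^\delta\mu_{\beta,y}(E_r)\,dy\,,
\end{equation}
where $\mu_{\beta,y}$ is any translation-invariant Gibbs measure of $\fu+\beta(\fg+y\fe)$.

Conditionally on the spins outside $B_r$, the Hamiltonian of $\mu_{\beta,y}$ differs from $\cH_{B_r}^{\fu+\beta\fg}$ in two ways. It contains the terms that cross the boundary of $B_r$, and at most $|B_{2r}|$ further terms of size at most $|\beta|\delta$. The total difference is $o(r^d)$, uniformly in $\beta\in J$ and $y\in[0,\delta]$. The law of $\sigma_{B_r}$ therefore has density at most $e^{o(r^d)}$ with respect to the measure proportional to $\exp(\cH_{B_r}^{\fu+\beta\fg})$.

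Apply Markov's inequality to $\exp((\beta_*-\beta)\cH^\fg_{B_r})$ under the latter measure. It bounds $\mu_{\beta,y}(E_r)$ for $\beta\in[\beta_1,\beta_2]$, and $\mu_{\beta,y}(E_r^c)$ for $\beta=\beta_3$, by
\[
\exp\Big(-|B_r|\big[F(\beta)-F(\beta_*)-(\beta-\beta_*)F'(\beta_*)\big]+o(r^d)\Big)\,.
\]
Here we used that the convergence in \eqref{eq:F} is uniform on $J$, by convexity. By strict convexity, the bracket is bounded below by a positive constant for these $\beta$. From \eqref{eq:D} we conclude that, for some $c_3>0$ and all large $r$,
\begin{equation}\label{eq:step}
|D_r|\leq e^{-c_3r^d}\quad\mbox{on $[\beta_1,\beta_2]$}\,,\qquad|D_r(\beta_3)|\geq\tfrac12|\beta_3|\,\eta\,e^{-cr^a}\,.
\end{equation}

On the other hand, both tilts lie in $\mathcal E_{J,A}$. Hence $D_r$ extends holomorphically to the complex $\frac1{2A}$-neighborhood of $J$, where $|D_r|\leq4A$. By Fact~\ref{fact:two}, the first bound in \eqref{eq:step} implies $|D_r(\beta_3)|\leq4A\,e^{-\omega c_3r^d}$, with $\omega>0$ independent of $r$. Since $a<d$, this contradicts the second bound for large $r$.

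If $\scS=\{\pm1\}$ and $\fg$ is spin-flip symmetric, then so are $\fe$ and the pair interaction used above. The argument therefore applies within the symmetric subspace as well. \qed

\appendix
\section{Proofs of Lemmas~\ref{lem:convex} and~\ref{lem:approx}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:convex}]
Let $\Lambda=B_N$ and $H=\cH^\fg_\Lambda$. If $\fg$ is trivial, changing $\sigma_x$ changes $H$ by at most $2\sum\|g_r\|_\infty$, the sum being over the balls $B(y,r)\ni x$ that are not contained in $\Lambda$. Summing over $x\in\Lambda$ shows that the oscillation of $H$ is $o(|\Lambda|)$. Hence $F$ is linear.

Suppose that $\fg$ is not trivial. Consider the measure on $\scS^\Lambda$ proportional to $\exp(\cH_\Lambda^{\fu+\beta\fg})$, with $\beta$ in a bounded interval. Its single-site conditional probabilities are bounded below. Let $\E_x$ be the conditional expectation given the spins off $x$, and let $f_x:=H-\E_xH$.

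By continuity there are $\ell$ and $\delta>0$ with the following property. Whenever $B(x,\ell)\subset\Lambda$, some pattern on $B(x,\ell)\setminus\{x\}$ forces two choices of $\sigma_x$ to give values of $H$ that differ by at least $\delta$. For these $x$ we get $\Cov(H,f_x)=\E f_x^2\geq c$, and for all $x$ this covariance is nonnegative.

Moreover, $\E_xf_x=0$ and $\|f_x\|_\infty\leq C$. So for $x\neq y$, the quantity $|\E f_xf_y|$ is at most $C$ times the oscillation of $f_y$ in the variable $\sigma_x$. This oscillation is at most $C\sum_{B(z,r)\ni x,y}(\|u_r\|_\infty+\|g_r\|_\infty)$, which is summable in $x$. Hence $\Var(\sum_xf_x)\leq C|\Lambda|$, and Cauchy--Schwarz gives $\Var(H)\geq c|\Lambda|$ for large $N$. The second derivative of the finite-volume free energy is $\Var(H)/|\Lambda|$, so the lemma follows on letting $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
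Multiply $h$ by a fixed Gevrey cutoff of order $s$ that equals $1$ on $[-1,1]$ and is supported in the interior of $I_\rho$, and call the product $\psi$. The Leibniz rule gives $|\psi^{(k)}|\leq\eta\,C^{k+1}(k!)^s$. Integrating by parts $k$ times and optimizing in $k$, we get $|\widehat\psi(\lambda)|\leq C\eta\exp(-3c|\lambda|^{1/s})$ for some $c>0$. Let $\Lambda_t:=(c/t)^{s/(s-1)}$ and
\[
h_t(z):=\frac1{2\pi}\int_{|\lambda|\leq\Lambda_t}\widehat\psi(\lambda)\,(e^{i\lambda z}-1)\,d\lambda\,.
\]
This function is entire and real, and it vanishes at $0$. On $[-1,1]$ it tends to $\psi-\psi(0)=h$ as $t\to0$. For $z\in U_t$ and $|\lambda|\leq\Lambda_t$ we have $|e^{i\lambda z}|\leq e^{t|\lambda|}\leq\exp(c|\lambda|^{1/s})$, which gives $|h_t|\leq C\eta$ on $U_t$. In the same way, on $U_{t'}$,
\[
|h_{t'}-h_t|\leq C\eta\int_{|\lambda|>\Lambda_t}e^{-2c|\lambda|^{1/s}}\,d\lambda\leq C\eta\,e^{-c\Lambda_t^{1/s}}\,.
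\]
Since $\Lambda_t^{1/s}=(c/t)^{1/(s-1)}$, this is the required bound.
\end{proof}

\end{document}
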